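# Global dynamics below the ground state for mass-critical NLS under nonlinearity management

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the mass-critical nonlinear Schrödinger equation, in any space dimension, when the nonlinearity is multiplied by an arbitrary bounded measurable function of time. The equation has no conserved energy. We prove that every $L^2$ solution is global and scatters if the coefficient is nonnegative. For a coefficient of either sign, the same holds below the sharp mass threshold given by the ground state. The proof relies on a critical element, long time estimates for finite differences, and virial identities.

## 1. Introduction

We study the Cauchy problem
$$
\begin{cases} i\partial_tu+\Delta u=a(t)|u|^{4/d}u,\quad x\in\mathbb R^d,\ t\in\mathbb R,\\ u(0)=u_0\in L^2(\mathbb R^d),\end{cases}\tag{1.1}
$$
where $d\ge1$ and $a\in L^\infty(\mathbb R)$ is real valued. For $d=2$, this is the model for a condensate whose scattering length is modulated by a Feshbach resonance, and for a beam in a layered Kerr medium. Such a modulation is called nonlinearity management, and has been proposed as a way of stabilizing solitons; see [1, 17, 21].

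Set $q=2+\frac4d$. As recalled in Section 2, (1.1) has a unique maximal solution in $C_tL^2_x\cap L^q_{t,\rm loc}L^q_x$, and the mass $M(u)=\|u\|_{L^2}^2$ is conserved. The energy is not: formally,
$$
\frac{d}{dt}\Big(\frac12\|\nabla u\|_{L^2}^2+\frac{a(t)}q\|u\|_{L^q}^q\Big)=\frac{a'(t)}q\|u\|_{L^q}^q .
$$
Even for smooth periodic $a$, this identity allows exponential growth. For measurable $a$ it gives no information.

**Definition 1.1.** A solution $u$ *scatters* if it is global and $e^{-it\Delta}u(t)$ has limits in $L^2$ as $t\to\pm\infty$.

Let $Q$ be the ground state, that is, the positive radial solution in $H^1$ of $\Delta Q-Q+Q^{1+4/d}=0$. It gives the best constant in the Gagliardo–Nirenberg inequality [24]:
$$
\|f\|_{L^q}^q\le\frac{d+2}{d}\Big(\frac{M(f)}{M(Q)}\Big)^{2/d}\|\nabla f\|_{L^2}^2.\tag{1.2}
$$
Our main result shows that no modulation can produce collapse, or sustain a localized state, below the static threshold.

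**Theorem 1.2.** *Let $d\ge1$, $\kappa,A\ge0$ and $m>0$, with*
$$
\kappa\, m^{2/d}<M(Q)^{2/d}.
$$
*There exists $C=C(d,\kappa,A,m)$ such that for every measurable $a:\mathbb R\to[-\kappa,A]$ and every $u_0$ with $M(u_0)\le m$, the solution of (1.1) is global, scatters, and satisfies*
$$
\|u\|_{L^q(\mathbb R\times\mathbb R^d)}\le C.
$$
*In particular, if $a\ge0$, then every $L^2$ solution is global and scatters.*

**Corollary 1.3.** *Let $a$ and $u_0$ be as in Theorem 1.2.*

*(i) If $u_0\in H^1$, then $\sup_t\|\nabla u(t)\|_{L^2}\le C\|\nabla u_0\|_{L^2}$, and $u$ scatters in $H^1$.*

*(ii) If $a_n:\mathbb R\to[-\kappa,A]$ converges to $a$ weakly-$*$ in $L^\infty$, then the corresponding solutions with datum $u_0$ converge to $u$ in $L^\infty(\mathbb R;L^2)\cap L^q(\mathbb R\times\mathbb R^d)$.*

**Remark 1.4.** The threshold is sharp. For $a\equiv-\kappa<0$, the standing wave $\kappa^{-d/4}e^{it}Q$ has exactly the threshold mass, and its pseudo-conformal transform blows up in finite time. We make no claim above the threshold.

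**Remark 1.5.** By a change of time variable, the theorem also covers $i\partial_tu+\gamma(t)\Delta u=\pm|u|^{4/d}u$ when $\gamma$ is measurable and lies between two positive constants.

For constant $a$, Theorem 1.2 is due to Dodson [10, 11, 12, 13], after results in the radial case such as [18]. Wang [23] recently gave another proof of the defocusing case in dimension two. Both proofs use the energy: Dodson excludes frequency cascades by its conservation, and Wang works with a modified energy.

For time-dependent coefficients, Cazenave and Scialom [6] considered $a(t)=\theta(\omega t)$ with $\theta$ periodic. They proved convergence to the averaged equation as $\omega\to\infty$, and global existence for large $\omega$ when the averaged solution decays. Blow-up for oscillating focusing coefficients is studied in [9]. Perturbation of Dodson's theorem only reaches coefficients which are close to a constant, or oscillate rapidly around one. As far as we know, large data scattering was open even for $d=2$ and $a(t)=2+\cos t$. For general measurable $a\ge0$, so was global existence for smooth data.

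We follow the concentration/compactness and rigidity method of Kenig and Merle [16], in the mass-critical form of [22], and we treat the coefficient as part of the compact object. We do not use Dodson's theorem, but we borrow three ideas from its proof [10, 13]: long time Strichartz estimates, a frequency-localized version of the interaction Morawetz estimate, and the flattening of the peaks of the frequency scale. Our long time estimate is stated for finite differences of the solution. For $d\le2$, it uses a bilinear estimate derived from the local conservation of mass, in the spirit of Planchon–Vega [20], Ifrim–Tataru [14] and Wang [23].

The main difficulty is to exclude cascades without the energy. We reduce to a solution whose scale is exponentially monotone. The long time estimate at one end of its lifespan gives one derivative. At the other end, after a pseudo-conformal transformation, it gives finite variance. The virial identity, which does not involve $a'$, then yields a contradiction.

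### Organization of the paper

Section 2 contains the linear estimates and the local theory. In Section 3 we construct a critical element, assuming that Theorem 1.2 fails. The long time estimates are proved in Section 4. In Section 5 we rule out the critical element.

### Notations

We write $F(u)=|u|^{4/d}u$. For a time interval $I$, we abbreviate $L^p(I\times\mathbb R^d)$ to $L^p(I)$, and we set
$$
\|v\|_{S(I)}=\|v\|_{L^\infty(I;L^2)}+\|v\|_{L^q(I)}.
$$
The numbers $\kappa$ and $A$ are fixed. We denote by $\mathcal A$ the set of measurable functions $a:\mathbb R\to[-\kappa,A]$ with the weak-$*$ topology; it is compact and metrizable. A *solution* is a solution of the equation in (1.1) for some $a\in\mathcal A$. The constants implicit in $\lesssim$ and $\sim$ never depend on $a$.

## 2. Strichartz estimates and local theory

### 2.1. Symmetries and linear estimates

Let $\mathcal G$ be the group of unitary operators
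$$
gf(x)=N^{d/2}e^{i\theta+i\xi_0\cdot x}f(N(x-x_0)).
$$
If $g_n$ leaves every compact subset of $\mathcal G$, then $g_n\to0$ in the weak operator topology. If $v$ is a solution with coefficient $a$, then
$$
T_gv(t,x)=N^{d/2}e^{i(\theta+\xi_0\cdot x-t|\xi_0|^2)}v\big(N^2t,N(x-x_0-2t\xi_0)\big)
$$
is a solution with coefficient $a(N^2t)$. Time translations and the time reversal $\bar v(-t)$ also map solutions to solutions. So does the pseudo-conformal transformation
$$
\tilde v(s,y)=s^{-d/2}e^{i|y|^2/4s}\,v(-1/s,y/s),\qquad s>0,\tag{2.1}
$$
with coefficient $a(-1/s)$. All these maps preserve the mass and the space-time $L^q$ norm.

Let $(i\partial_t+\Delta)v=G$ on $I$, and $t_*\in I$. The Strichartz estimates [15] give
$$
\|v\|_{S(I)}\lesssim\|v(t_*)\|_{L^2}+\|G\|_{L^{q'}(I)+L^1(I;L^2)},\tag{2.2}
$$
and, when $d\ge3$,
$$
\|v\|_{L^2_tL_x^{2d/(d-2)}}\lesssim\|v(t_*)\|_{L^2}+\|G\|_{L^2_tL_x^{2d/(d+2)}}.\tag{2.3}
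$$
We also use the Christ–Kiselev lemma [7]: an $L^{p_1}_t\to L^{p_2}_t$ bound for a vector-valued integral operator, with $p_1<p_2$, persists when the kernel is restricted to $s<t$. Together with local smoothing [8], it shows that if $v$ has frequencies in $\{|\zeta|\ge\mu\}$, then on every ball $B_R$ of radius $R$,
$$
\|v\|_{L^2(I\times B_R)}\lesssim_R\mu^{-1/2}\big(\|v(t_*)\|_{L^2}+\|G\|_{L^{q'}(I)}\big).\tag{2.4}
$$
In particular, $f\mapsto e^{it\Delta}f$ is compact from $L^2$ to $L^2_{\rm loc}(\mathbb R^{1+d})$.

The linear profile decomposition [3, 4, 19] states that, up to a subsequence, a bounded sequence in $L^2$ can be written, for every $k$, as
$$
f_n=\sum_{j\le k}g_n^je^{it_n^j\Delta}\phi^j+r_n^k,
$$
where $g^j_n\in\mathcal G$, $e^{-it_n^j\Delta}(g_n^j)^{-1}f_n\rightharpoonup\phi^j$, and $\lim_k\limsup_n\|e^{it\Delta}r_n^k\|_{L^q(\mathbb R)}=0$. We only need the following consequence.

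**Lemma 2.1.** *Let $f_n$ be bounded in $L^2$, and let $I_n$ be intervals with $\liminf\|e^{it\Delta}f_n\|_{L^q(I_n)}>0$. Up to a subsequence, there exist $s_n\in I_n$ and $g_n\in\mathcal G$ such that $g_n^{-1}e^{is_n\Delta}f_n$ has a nonzero weak limit.*

*Proof.* Along a subsequence, some profile $\phi$, with scales $N_n$ and times $t_n$, satisfies $\|e^{it\Delta}\phi\|_{L^q(N_n^2I_n+t_n)}\ge c>0$. These intervals therefore meet a fixed compact set, and we may choose $s_n\in I_n$ with $N_n^2s_n+t_n\to s\in\mathbb R$. For $g\in\mathcal G$ of scale $N$ we have $e^{it\Delta}g=g'e^{iN^2t\Delta}$ with $g'\in\mathcal G$. We thus obtain the weak limit $e^{is\Delta}\phi\neq0$. ∎

### 2.2. Local well-posedness and stability

**Lemma 2.2.** *Let $a\in\mathcal A$ and $u_0\in L^2$.*

*(i) There is a unique maximal solution $u$ of (1.1), and its mass is conserved. If its $L^q$ norm is finite on $[0,T_+)$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges as $t\to\infty$. The same holds for negative times. If $M(u_0)$ is small, then $\|u\|_{S(\mathbb R)}\lesssim\|u_0\|_{L^2}$.*

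*(ii) Let $0\in I$, $\|\tilde u\|_{L^q(I)}\le\Gamma$, and*
$$
e(t)=\tilde u(t)-e^{it\Delta}u_0+i\int_0^te^{i(t-s)\Delta}a(s)F(\tilde u(s))\,ds.
$$
*If $\|e\|_{S(I)}\le\varepsilon(\Gamma)$, then $u$ exists on $I$ and $\|u-\tilde u\|_{S(I)}\le C(\Gamma)\|e\|_{S(I)}$.*

*Sketch of the proof.* The standard arguments [5, 22] apply without change, since they only use (2.2) and
$$
\|a(F(u)-F(\tilde u))\|_{L^{q'}}\lesssim\big(\|u\|_{L^q}^{4/d}+\|\tilde u\|_{L^q}^{4/d}\big)\|u-\tilde u\|_{L^q}.
$$
For (i), one uses a contraction. For (ii), one splits $I$ into a number of intervals depending only on $\Gamma$, on each of which $\|\tilde u\|_{L^q}$ is small, and iterates. ∎

**Lemma 2.3.** *Let $a_n\to a$ in $\mathcal A$, and let $u_n$ be solutions with coefficient $a_n$.*

*(i) Let $u\in L^q(I)$ be a solution with coefficient $a$, where $0\in I$. If $u_n(0)\to u(0)$ in $L^2$, then $u_n$ exists on $I$ for large $n$, and $u_n\to u$ in $S(I)$.*

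*(ii) If $\|u_n\|_{S(I_n)}$ is bounded, then $\mathbf 1_{I_n}u_n$ is precompact in $L^2_{\rm loc}(\mathbb R^{1+d})$. If moreover $I_n=\mathbb R$ and $u_n(0)\rightharpoonup0$, then $u_n\to0$ in $L^2_{\rm loc}$.*

*Proof.* (i) By Lemma 2.2 (ii), it suffices to show that $\int_0^te^{i(t-s)\Delta}(a_n-a)G\,ds\to0$ in $S(\mathbb R)$ for $G\in L^{q'}$. By (2.2) and density, we may take $G\in C_c^\infty$. Then $\int_0^t(a_n-a)e^{-is\Delta}G\,ds\to0$ in $H^1$, uniformly in $t$. We conclude by Sobolev embedding on a compact time interval containing the support of $G$, and by (2.2) outside it.

(ii) Given $\varepsilon>0$, split $I_n$ into $O_\varepsilon(1)$ intervals on which $\|F(u_n)\|_{L^{q'}}\le\varepsilon$. On each of them, $u_n$ is $O(\varepsilon)$-close in $L^\infty L^2$ to a free wave of bounded mass. Precompactness follows from that of free waves.

In the last case, let $v\in L^q(\mathbb R)$ be a limit point. Along a subsequence, $F(u_n)\to F(v)$ in $L^1_{\rm loc}$, so $a_nF(u_n)\rightharpoonup aF(v)$ in $L^{q'}$. Hence $v$ satisfies Duhamel's formula with zero datum, and $v=0$ by uniqueness. ∎

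### 2.3. Local conservation laws

If $(i\partial_t+\Delta)W=a(t)F(W)+\mathcal E$, then $\rho=|W|^2$ and $p=\operatorname{Im}(\overline W\nabla W)$ satisfy
$$
\partial_t\rho+2\operatorname{div}p=2\operatorname{Im}(\overline W\mathcal E),\tag{2.5}
$$
$$
\partial_tp+2\operatorname{div}\operatorname{Re}(\nabla\overline W\otimes\nabla W)-\tfrac12\nabla\Delta\rho+\tfrac{2a(t)}{d+2}\nabla|W|^q=2\operatorname{Re}(\overline{\mathcal E}\nabla W)-\nabla\operatorname{Re}(\overline W\mathcal E).\tag{2.6}
$$
We apply these identities to functions with compact spectrum, and once to a solution with $\nabla u\in S$ locally in time. In the latter case they are justified by mollification in $x$.

## 3. Construction of a critical element

Let $\mathcal L(m)$ be the supremum of $\|u\|_{L^q(I)}$ over all solutions of mass at most $m$ on compact intervals $I$, the coefficient ranging over $\mathcal A$. Set $M_c=\sup\{m:\mathcal L(m)<\infty\}$. By Lemma 2.2, $M_c>0$. From now on we assume that Theorem 1.2 fails. Then $M_c<\infty$ and
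$$
\kappa_*:=\big(M(Q)/M_c\big)^{2/d}>\kappa.\tag{3.1}
$$
We call a maximal solution *critical* if it has mass $M_c$ and its $L^q$ norm is infinite near both ends of its lifespan. If $0$ belongs to the lifespan, we call $(a,u(0))$ a *critical pair*.

**Proposition 3.1.** *Let $u_n$ be solutions with $\limsup M(u_n)\le M_c$, whose $L^q$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ tend to infinity. After extracting a subsequence and applying symmetries $T_{g_n}$, the pairs $(a_n,u_n(0))$ converge in $\mathcal A\times L^2$ to a critical pair.*

*Proof.* **Step 1.** We find a nonzero weak limit. Choose $I_n=[0,b_n]$ with $\|u_n\|_{L^q(I_n)}=1$. By Lemma 2.2 (ii), $\|e^{it\Delta}u_n(0)\|_{L^q(I_n)}$ is bounded from below. We apply Lemma 2.1, followed by a time translation and a symmetry. This transforms $u_n$ into a solution $v_n$, and $I_n$ into $[\alpha_n,\beta_n]\ni0$, with
$$
e^{-i\alpha_n\Delta}v_n(\alpha_n)\rightharpoonup\psi\ne0 .
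$$
By Lemma 2.3 (ii), we may assume that $\mathbf 1_{[\alpha_n,\beta_n]}v_n\to v_\infty$ in $L^2_{\rm loc}$.

If $v_\infty=0$, then $\mathbf 1_{[\alpha_n,\beta_n]}a_nF(v_n)\rightharpoonup0$ in $L^{q'}$, and Duhamel's formula gives $v_n(0)\rightharpoonup\psi$. If $v_\infty\neq0$, there is a time $t$ which, along a subsequence, belongs to $[\alpha_n,\beta_n]$ and at which $v_n(t)$ has a nonzero weak limit. In both cases, after another time translation,
$$
0\in[\alpha_n,\beta_n],\qquad v_n(0)\rightharpoonup\phi\ne0.
$$
We may assume that the coefficients $a_n$ of $v_n$ converge to some $a\in\mathcal A$.

**Step 2.** We claim that $M(\phi)=M_c$; the decoupling argument below goes back to [2]. Otherwise $M(\phi)<M_c$ and $\limsup M(v_n(0)-\phi)<M_c$. Let $U_n$ and $Z_n$ be the solutions with coefficient $a_n$ and data $\phi$ and $v_n(0)-\phi$. They are global and bounded in $S(\mathbb R)$. By Lemma 2.3, $U_n$ converges in $L^q(\mathbb R)$, and $Z_n\to0$ in $L^2_{\rm loc}$. Hence
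$$
|F(U_n+Z_n)-F(U_n)-F(Z_n)|\lesssim|U_n||Z_n|^{4/d}+|U_n|^{4/d}|Z_n|\longrightarrow0\quad\text{in }L^{q'}(\mathbb R).
$$
Lemma 2.2 (ii) then bounds $v_n$ in $L^q(\mathbb R)$, a contradiction.

**Step 3.** We now have $v_n(0)\to\phi$ strongly. By Lemma 2.3 (i), the solution $v$ associated with $(a,\phi)$ is critical. Choose $\alpha<0$ with $\|v\|_{L^q([\alpha,0])}=2$. Since $\|v_n\|_{L^q([\alpha_n,0])}\le1$, we have $\alpha_n\in[\alpha,0]$ for large $n$, and we may assume $\alpha_n\to\alpha_\infty$. Then $(a_n(\alpha_n+\cdot),v_n(\alpha_n))$ converges to the critical pair $(a(\alpha_\infty+\cdot),v(\alpha_\infty))$. The time $\alpha_n$ corresponds to the original time $0$, so the proof is complete. ∎

Since $\mathcal L(M_c+1/n)=\infty$, Proposition 3.1 shows that critical solutions exist.

Fix a Gaussian $\gamma$. The function $f\mapsto\sup_{g\in\mathcal G}|\langle f,g\gamma\rangle|$ is continuous, $\mathcal G$-invariant and positive for $f\ne0$. By Proposition 3.1, it exceeds some $c_0>0$ on all critical pairs. Every critical pair is thus the image under a symmetry of an element of
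$$
\mathcal K=\{(a,f)\text{ critical}:|\langle f,\gamma\rangle|\ge c_0\}.
$$
The set $\mathcal K$ is compact. Indeed, for a sequence in $\mathcal K$, the symmetries given by Proposition 3.1 cannot tend weakly to zero, so they stay in a compact subset of $\mathcal G$.

Let $u$ be a critical solution. Split its lifespan into intervals $I_j=[t_j,t_{j+1}]$, $j\in\mathbb Z$, with $\|u\|_{L^q(I_j)}=1$. Write $u(t_j+\cdot)=T_{g_j}u^j$, where $u^j$ is the solution associated with an element of $\mathcal K$. Let $N_j,\xi_j,x_j$ be the parameters of $g_j$, and set $x_j(t)=x_j+2(t-t_j)\xi_j$.

**Lemma 3.2.** *Uniformly over all critical solutions and all $j$,*
$$
|I_j|\sim N_j^{-2},\qquad N_{j+1}\sim N_j,\qquad|\xi_{j+1}-\xi_j|\lesssim N_j.
$$
*With $\ell_j=N_j^2|I_j|$, the functions $u^j(t)$, $0\le t\le\ell_j$, lie in a fixed compact subset of $L^2$. The functions $\mathbf 1_{[0,\ell_j]}u^j$ lie in a fixed compact subset of $L^q(\mathbb R^{1+d})$.*

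*Proof.* By Lemma 2.3 (i), the time at which the $L^q$ norm reaches $1$ is a continuous positive function on $\mathcal K$, and the solution up to that time depends continuously on the pair. This gives $\ell_j\sim1$ and the compactness statements. Next, $u^j(\ell_j)$ and $u^{j+1}(0)$ differ by an element of $\mathcal G$, whose scale is $N_{j+1}/N_j$ and whose frequency is $(\xi_{j+1}-\xi_j)/N_j$. Both functions lie in a compact set that does not contain $0$, so this element stays in a compact subset of $\mathcal G$. ∎

## 4. Long time estimates

In this section $u$ is a critical solution, and all constants are independent of $u$. A *block* is a set $J=\{j_1,\dots,j_2\}$ of consecutive integers. We associate with it
$$
I=[t_{j_1},t_{j_2+1}],\qquad K=\sum_{j\in J}N_j.
$$

### 4.1. Finite differences

Let $\xi(t)$ be the piecewise affine function with $\xi(t_j)=\xi_j$, so that $\int_I|\dot\xi|\,dt\lesssim K$. For $h\in\mathbb R^d$, set
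$$
\tau_hv(t,x)=e^{-ih\cdot\xi(t)}v(t,x+h),\qquad u_h=\tau_hu,\qquad w_h=u_h-u,\qquad\nabla_\xi=\nabla-i\xi(t).
$$
Then
$$
(i\partial_t+\Delta)u_h=aF(u_h)+(h\cdot\dot\xi)u_h.\tag{4.1}
$$
We use the norms
$$
Y(v)=\sup_{y\in\mathbb R^d}\big\||u_y|^{2/d}v\big\|_{L^2(I)},\qquad\|v\|_{X(I)}=\|v\|_{S(I)}+Y(v).
$$
They are invariant under $\tau_h$. Hölder's inequality gives
$$
\big\||f|^{2/d}v\big\|_{L^2(I)}\le\|f\|_{L^q(I)}^{2/d}\|v\|_{L^q(I)},\tag{4.2}
$$
so $\|v\|_{X(I)}$ is finite whenever $\|v\|_{S(I)}$ is. By Lemma 3.2 and (4.2), there is a bounded nondecreasing function $\omega$, with $\omega(0+)=0$, such that
$$
\|w_h\|_{X(I_j)}\le\omega(|h|N_j).\tag{4.3}
$$
Define
$$
\sigma(\Lambda)=\sup_{|h|\le1/\Lambda}\|w_h\|_{X(I)}.
$$
Since $w_{h+h'}=\tau_{h'}w_h+w_{h'}$, we have $\|w_h\|_{X(I)}\le(1+\Lambda|h|)\sigma(\Lambda)$ for all $h$.

Fix an even Schwartz function $\psi$ such that $0\le\hat\psi\le1$, $\hat\psi(\zeta)=1$ for $|\zeta|\le1$, and $\hat\psi(\zeta)=0$ for $|\zeta|\ge2$. With $\psi_\Lambda(h)=\Lambda^d\psi(\Lambda h)$, let
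$$
\Pi_\Lambda=\int\psi_\Lambda(h)\,\tau_h\,dh.
$$
This is the Fourier multiplier $\hat\psi((\zeta-\xi(t))/\Lambda)$. It is bounded on $X(I)$, uniformly in $\Lambda$.

**Lemma 4.1.** *Let $W=\Pi_\Lambda u$ and $\sigma=\sigma(\Lambda)$. Then*
$$
\|W-u\|_{X(I)}\lesssim\sigma,\qquad\|\nabla_\xi W\|_{X(I)}\lesssim\Lambda\sigma,\qquad\|\Pi_\Lambda w_h\|_{X(I)}\lesssim|h|\Lambda\sigma.
$$
*If $\Lambda\ge K$ and $\sigma\le1$, then $\mathcal E=(i\partial_t+\Delta)W-aF(W)$ satisfies*
$$
\|W\mathcal E\|_{L^1(I)}\lesssim\sigma^2+\sigma K/\Lambda,\qquad\|\mathcal E\,\nabla_\xi W\|_{L^1(I)}\lesssim\Lambda\sigma^2.
$$

*Proof.* The first three bounds follow from
$$
W-u=\int\psi_\Lambda w_h\,dh,\qquad\nabla_\xi W=-\int\nabla\psi_\Lambda\,w_h\,dh,\qquad\Pi_\Lambda w_h=\int_0^1\tau_{\theta h}(h\cdot\nabla_\xi W)\,d\theta.\tag{4.4}
$$
By (4.1), and since $\psi$ is even, $\mathcal E=\mathcal E_1+\mathcal E_2$ with
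$$
\mathcal E_1=a\int\psi_\Lambda(h)\big(F(u_h)-F(W)\big)dh,\qquad\mathcal E_2=\int\psi_\Lambda(h)(h\cdot\dot\xi)\,w_h\,dh.
$$
We have $\|\mathcal E_2\|_{L^1L^2}\lesssim\sigma K/\Lambda$, which is enough for both estimates.

For $\mathcal E_1$, let $z_h=u_h-W$ and $V_h=(|W|+|z_h|)^{4/d}$. Then $\|z_h\|_{X(I)}\lesssim(1+\Lambda|h|)\sigma$. Since $|W|+|z_h|\le|u_h|+2|u|+2|W-u|$, inequality (4.2) gives
$$
\iint V_h|v_1||v_2|\,dx\,dt\lesssim\|v_1\|_{X(I)}\|v_2\|_{X(I)}.
$$
The bound $|F(u_h)-F(W)|\lesssim V_h|z_h|$ now yields the estimate for $\mathcal E_1\nabla_\xi W$.

Finally, $\int\psi_\Lambda z_h\,dh=0$, so we may subtract the real-linear term $F'(W)z_h$ in the definition of $\mathcal E_1$. Considering separately $|z_h|\le|W|/2$ and $|z_h|>|W|/2$, we find
$$
|W|\,|F(W+z_h)-F(W)-F'(W)z_h|\lesssim V_h|z_h|^2.
$$
Hence $\|W\mathcal E_1\|_{L^1(I)}\lesssim\sigma^2$. ∎

### 4.2. High frequencies

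The next lemma shows that fast waves interact weakly with $u$, uniformly in the number of intervals in the block.

**Lemma 4.2.** *For every $\delta\in(0,1)$ there exist $\eta\in(0,1)$ and $B>1$ with the following property. Assume that $\Lambda_0\ge K$ and $\sigma(\Lambda_0)\le\eta$. If $t_*\in I$, $y\in\mathbb R^d$ and*
$$
(i\partial_t+\Delta)v=|u_y|^{2/d}\varphi+G\quad\text{on }I,
$$
*then*
$$
\|(1-\Pi_{B\Lambda_0})v\|_{X(I)}\lesssim\|v(t_*)\|_{L^2}+\|G\|_{L^1(I;L^2)}+\delta\|\varphi\|_{L^2(I)},
$$
*with a constant independent of $\delta$.*

*Proof.* Set $\Lambda=B\Lambda_0$. After a Galilean transformation we may assume $\xi(t_*)=0$, so that $|\xi(t)|\lesssim K$ on $I$. Let $P$ be a smooth Littlewood–Paley multiplier, equal to $0$ for $|\zeta|\le\Lambda/4$ and to $1$ for $|\zeta|\ge\Lambda/2$. For large $B$ we have $1-\Pi_\Lambda=(1-\Pi_\Lambda)P$, so it suffices to estimate $Pv$. We first show that, when $G=0$,
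$$
Y(Pv)\lesssim\delta\big(\|Pv\|_{S(I)}+\|\varphi\|_{L^2(I)}\big).\tag{4.5}
$$
In Steps 1 and 2 we write $v$ for $Pv$, and we normalize $\|v\|_{S(I)}+\|\varphi\|_{L^2(I)}=1$.

**Step 1.** Proof of (4.5) for $d\ge3$. By Lemma 3.2, there is $R=R(\delta)$ such that on each $I_j$,
$$
|u|^{2/d}\le V+RN_j\mathbf 1_{\{|x-x_j(t)|\le R/N_j\}},\qquad\|V\|_{L^\infty_tL^d_x}\le\delta.
$$
The forcing term is bounded in $L^2_tL_x^{2d/(d+2)}$, by Hölder's inequality and the conservation of mass. By (2.3), any translate of $V$ therefore contributes $O(\delta)$ to $Y(v)$.

On $I_j$, the forcing term is also bounded in $L^{q'}(I_j)$. After undoing the symmetry $T_{g_j}$, the frequencies of $v$ are $\gtrsim\Lambda/N_j$. By (2.4), any translate of the second term contributes $O_R((N_j/\Lambda)^{1/2})$ in $L^2(I_j)$. Summing the squares, we get
$$
Y(v)\lesssim\delta+C(R)(K/\Lambda)^{1/2}.
$$
This gives (4.5) for large $B$.

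**Step 2.** Proof of (4.5) for $d\le2$. Let $W=\Pi_{\Lambda_0}u$, and let $Y_W$ be defined like $Y$, with $W$ in place of $u$. By Lemma 4.1 and (4.2), for any function $f$,
$$
Y(f)\lesssim Y_W(f)+\eta^{2/d}\|f\|_{L^q(I)}.\tag{4.6}
$$
Using smooth multipliers whose kernels are uniformly bounded in $L^1$, decompose $v$ into pieces $v_{\mu,e}$. Here $\mu\gtrsim\Lambda$ is dyadic, $e$ is one of the vectors $\pm e_k$, and $v_{\mu,e}$ has frequencies in $\{|\zeta|\sim\mu,\ e\cdot\zeta\gtrsim\mu\}$. Consider one piece $f=v_{\mu,e}$, with $e=e_1$ for definiteness.

Let $\rho_f$ and $p_f$ be the integrals of $|f|^2$ and $\operatorname{Im}(\bar f\partial_1f)$ with respect to $x_2$; there is no integration if $d=1$. Define $\rho_W$ and $p_W$ in the same way. The frequencies of $W$ are $O(\Lambda_0)$, so Bernstein's inequality gives, in both dimensions,
$$
|W(t,x)|^{4/d}\lesssim\Lambda_0\,\rho_W(t,x_1).\tag{4.7}
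$$
Let $b(t)=\iint_{s>s'}\rho_f(t,s)\rho_W(t,s')\,ds\,ds'$, and let $G_f=(i\partial_t+\Delta)f$. By the local conservation of mass,
$$
b'=2\int(p_f\rho_W-\rho_fp_W)\,ds+O\big(\|fG_f\|_{L^1_x}+\|W\mathcal E\|_{L^1_x}\big).
$$
The integral equals $\operatorname{Im}\int\overline H\,\partial_sH$, where $H=f(s,x_2)\overline W(s,x_2')$. For large $B$, the frequencies of $H$ in the variable $s$ are positive and $\gtrsim\mu$. The integral is thus $\gtrsim\mu\int\rho_f\rho_W\,ds$.

Moreover $|b|\lesssim1$, and $\|W\mathcal E\|_{L^1(I)}\lesssim1$ by Lemma 4.1. Since $G_f$ is the convolution of $|u_y|^{2/d}\varphi$ with a kernel bounded in $L^1$, we also have $\|fG_f\|_{L^1(I)}\lesssim Y(f)$. The same argument applies to every translate of $W$. Integrating in time and using (4.7) and (4.6), we obtain
$$
Y_W(f)^2\lesssim\frac{\Lambda_0}\mu\big(1+Y(f)\big)\lesssim\frac{\Lambda_0}\mu\big(1+Y_W(f)\big).
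$$
Hence $Y_W(f)\lesssim(\Lambda_0/\mu)^{1/2}$. Summing over the pieces and using (4.6) again, we get $Y(v)\lesssim B^{-1/2}+\eta^{2/d}$. This gives (4.5) for large $B$ and small $\eta$.

**Step 3.** Conclusion. Taking $\varphi=0$ in (4.5) and using (2.2), we find
$$
Y(Pe^{it\Delta}f)\lesssim\delta\|f\|_{L^2}.
$$
This controls the contribution of $v(t_*)$ and, by Minkowski's inequality, that of $G$. It remains to treat the case $v(t_*)=0$, $G=0$. By duality,
$$
\Big\|\int_Ie^{-is\Delta}P\big(|u_y|^{2/d}\varphi\big)\,ds\Big\|_{L^2}\lesssim\delta\|\varphi\|_{L^2(I)}.
$$
Since $q>2$, the Strichartz estimate and the Christ–Kiselev lemma give $\|Pv\|_{S(I)}\lesssim\delta\|\varphi\|_{L^2(I)}$. Then (4.5) gives the same bound for $Y(Pv)$. ∎

### 4.3. The main estimate

**Proposition 4.3.** *For every block, every $t_*\in I$ and every $h\in\mathbb R^d$,*
$$
\|w_h\|_{X(I)}\lesssim\|w_h(t_*)\|_{L^2}+|h|K.
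$$

*Proof.* By (4.1),
$$
(i\partial_t+\Delta)w_h=|u|^{2/d}\varphi_1+|u_h|^{2/d}\varphi_2+G,
$$
with $\|\varphi_k\|_{L^2(I)}\lesssim Y(w_h)$ and $\|G\|_{L^1L^2}\lesssim|h|K$. We apply Lemma 4.2, by linearity, to $(1-\Pi_\Lambda)w_h$, and Lemma 4.1 to $\Pi_\Lambda w_h$. We fix $\delta$ so small that the term $\delta Y(w_h)$ can be absorbed. This fixes $\eta$ and $B$, and gives a constant $C_1$ such that
$$
\|w_h\|_{X(I)}\le C_1\big(\|w_h(t_*)\|_{L^2}+|h|K+|h|\Lambda\sigma(\Lambda)\big)\tag{4.8}
$$
whenever $\Lambda\ge BK$ and $\sigma(\Lambda/B)\le\eta$.

Choose $D\ge2$ with $6C_1D^{-1/2}\le\frac12$, and set $\eta_1=\eta/(6\sqrt{BD})$. Then choose $\varepsilon>0$ such that
$$
BD\varepsilon\le1,\qquad\omega(BD\varepsilon)\le\eta_1,\qquad C_1(\omega(\varepsilon)+\varepsilon)\le\eta_1/2.
$$
We claim that for every block,
$$
\sigma(K/\varepsilon)\le\eta_1.\tag{4.9}
$$
The proposition then follows from (4.8) with $\Lambda=BK/\varepsilon$.

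We prove (4.9) by induction on the cardinality of $J$. Let $D'\in\{D,BD\}$. Splitting $J$ greedily from the left, we obtain at most $2D'+1$ blocks, each of which is a single index or has sum at most $K/D'$. For $|h|\le D'\varepsilon/K$, the $X$ norm of $w_h$ on each of them is at most $\eta_1$: use (4.3) for a single index, and the induction hypothesis otherwise. Each of the three terms in the $X$ norm increases by a factor at most $\sqrt n$ when $n$ intervals are joined. Therefore
$$
\sigma\big(K/(D'\varepsilon)\big)\le6\sqrt{D'}\,\eta_1.
$$
Take $\Lambda=K/(D\varepsilon)$. The case $D'=BD$ shows that (4.8) applies. For $|h|\le\varepsilon/K$, the case $D'=D$ and (4.3) then give
$$
\|w_h\|_{X(I)}\le C_1\big(\omega(\varepsilon)+\varepsilon+6D^{-1/2}\eta_1\big)\le\eta_1 .
$$
This proves (4.9). ∎

**Corollary 4.4.** *Let $K_j$ be either $\sum_{i\le j}N_i$ or $\sum_{i\ge j}N_i$. If $K_j<\infty$, then $\|\nabla_\xi u\|_{S(I_j)}\lesssim K_j$.*

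*Proof.* Apply Proposition 4.3 to the block with endpoints $i$ and $j$, with $t_*=t_i$. Let $i$ tend to the end of $\mathbb Z$ at which the series converges. Then $\|w_h(t_i)\|_{L^2}\le\omega(|h|N_i)\to0$, so $\|w_h\|_{S(I_j)}\lesssim|h|K_j$. Divide by $|h|$ and let $h\to0$. ∎

## 5. Extinction of the critical element

### 5.1. A localized virial estimate

**Proposition 5.1.** *There exists $C$ such that, for every critical solution and all $j_1\le j_2$,*
$$
\sum_{j=j_1}^{j_2}N_j\le C(N_{j_1}+N_{j_2}).
$$

*Proof.* We use four parameters, chosen in this order: $R$ large, an integer $L$ large, $\varepsilon$ small and $\delta$ small. We assume that some block satisfies $N_{j_1}+N_{j_2}\le\delta K$, and we derive a contradiction.

**Step 1.** Frequency truncation. Let $\Lambda=K/\varepsilon$ and $W=\Pi_\Lambda u$. For small $\delta$, Proposition 4.3 with $t_*=t_{j_1}$, together with (4.3), gives $\sigma(\Lambda)\lesssim\varepsilon$. By Lemma 4.1,
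$$
\|W-u\|_{S(I)}\lesssim\varepsilon,\quad\|\nabla_\xi W\|_{S(I)}\lesssim K,\quad\|W\mathcal E\|_{L^1(I)}\lesssim\varepsilon^2,\quad\|\mathcal E\nabla_\xi W\|_{L^1(I)}\lesssim\varepsilon K.\tag{5.1}
$$
At the two endpoints of $I$, (4.3) and (4.4) give a better bound when $\delta$ is small:
$$
\|\nabla_\xi W\|_{L^2}\le\Lambda\int|\nabla\psi(h)|\,\omega(\delta|h|)\,dh\le\varepsilon K.\tag{5.2}
$$

**Step 2.** A slowly varying scale. Set
$$
n_j=\max_{H\ni j}\ \min_{i\in H}N_i,
$$
where $H$ ranges over the sets of $L$ consecutive integers. Let $C_0$ bound the ratios $N_{j\pm1}/N_j$. Then
$$
C_0^{-L}N_j\le n_j\le N_j,\qquad n_{j\pm1}\le C_0n_j.
$$
If $n_j<n_{j+1}$, an optimal set for $j+1$ must start at $j+1$. Shifting it by one to the left gives $n_j\ge\min(N_j,n_{j+1})$, hence $n_j=N_j$. The case $n_j>n_{j+1}$ is symmetric. Thus $n_j\sim N_j$, uniformly in $L$, whenever $n_j\ne n_{j+1}$.

Each connected component of $\{j:n_j>\lambda\}$ has at least $L$ elements. Counting the boundary points of this set and integrating in $\lambda$, we get
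$$
\sum_{j\in J}|n_{j+1}-n_j|\lesssim\frac1L\sum_{j\in J}n_j+N_{j_1}+N_{j_2}.\tag{5.3}
$$
Let $n(t)$ be the piecewise affine function with $n(t_j)=n_j$. On $I_j$ we have $n(t)\sim n_j\le N_j$. By the previous observation and $|I_j|\sim N_j^{-2}$,
$$
\int_{I_j}\frac{\dot n^2}{n^3}\,dt\lesssim|n_{j+1}-n_j|.\tag{5.4}
$$

**Step 3.** The virial identity. Let $\vartheta$ be smooth, concave and nondecreasing, with $\vartheta(r)=r$ on $[0,1]$ and $\vartheta$ constant on $[2,\infty)$. Define
$$
b(t,x)=R\,\vartheta\Big(\frac{n(t)|x|}{R}\Big)\frac x{|x|},\qquad\mathcal B(t)=\iint b(t,x-y)\cdot p(t,x)\,\rho(t,y)\,dx\,dy,
$$
where $\rho$ and $p$ are associated with $W$. The field $b$ is odd. Its derivative $\nabla b$ is symmetric and nonnegative, has the eigenvalue $n\vartheta'$ in the radial direction, and equals $n\,\mathrm{Id}$ for $|x|\le R/n$. Moreover,
$$
|b|\le2R,\qquad0\le\operatorname{div}b\le dn,\qquad|\Delta\operatorname{div}b|\lesssim n^3R^{-2},\qquad\partial_tb=\dot n\,\vartheta'x.
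$$
Write $p=\rho\nu$ and $\Theta=\nu(x)-\nu(y)$. Almost everywhere,
$$
\operatorname{Re}(\nabla\overline W\otimes\nabla W)=\nabla|W|\otimes\nabla|W|+\rho\,\nu\otimes\nu .
$$
From (2.5) and (2.6), with $b$ evaluated at $x-y$, we obtain
$$
\begin{aligned}
\mathcal B'={}&2\iint\nabla b\big(\nabla|W|(x),\nabla|W|(x)\big)\rho(y)+\frac{2a}{d+2}\iint\operatorname{div}b\;|W(x)|^q\rho(y)\\
&+\iint\Big(\nabla b(\Theta,\Theta)+\tfrac12\partial_tb\cdot\Theta\Big)\rho(x)\rho(y)-\frac12\iint\Delta\operatorname{div}b\;\rho(x)\rho(y)+\mathcal R,
\end{aligned}\tag{5.5}
$$
where
$$
\mathcal R=\iint\Big(2b\cdot\operatorname{Re}(\overline{\mathcal E}\nabla W)+\operatorname{div}b\,\operatorname{Re}(\overline W\mathcal E)\Big)(x)\,\rho(y)+2\iint b\cdot p(x)\operatorname{Im}(\overline W\mathcal E)(y).
$$
Since $b$ is odd, $\mathcal B$ and $\mathcal R$ are unchanged if we replace $\nabla W$ by $\nabla_\xi W$ and $p$ by $p-\xi\rho$. As $n\lesssim K$, the bounds (5.1) and (5.2) give
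$$
|\mathcal B(t_{j_1})|+|\mathcal B(t_{j_2+1})|+\int_I|\mathcal R|\,dt\lesssim R\varepsilon K.\tag{5.6}
$$
Completing the square in the radial component of $\Theta$, we see that the third integral in (5.5) is at least $-CR^2\dot n^2/n^3$. The fourth is $O(n^3R^{-2})$.

**Step 4.** Positivity. Below, $o(1)$ denotes a quantity which tends to $0$ as $R\to\infty$ and $\varepsilon\to0$, uniformly in $j$, $t$ and $L$.

For $t\in I_j$, let $\chi$ be a smooth cutoff to the ball of center $x_j(t)$ and radius $c_1R/N_j$, equal to $1$ on the ball of half that radius. For $c_1$ small, $\nabla b(t,x-y)=n\,\mathrm{Id}$ when $x,y\in\operatorname{supp}\chi$. By Lemma 3.2 and (5.1),
$$
\int\chi^2\rho\,dx=M_c+o(1),\qquad\|W\|_{L^q(I_j)}=1+o(1),\qquad\|(1-\chi)W\|_{L^q(I_j)}=o(1).
$$
Since $M(W)\le M_c$, inequality (1.2) gives
$$
\int\chi^2\big|\nabla|W|\big|^2=\big\|\nabla(\chi|W|)\big\|_{L^2}^2+\int\chi\Delta\chi\,\rho\ge\frac{d\,\kappa_*}{d+2}\|\chi W\|_{L^q_x}^q-CN_j^2R^{-2}.
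$$
Using $a\ge-\kappa$, the first line of (5.5) is therefore at least
$$
\frac{2d}{d+2}\,nM_c\Big((\kappa_*-o(1))\|\chi W\|_{L^q_x}^q-\kappa\|W\|_{L^q_x}^q\Big)-CnN_j^2R^{-2}.
$$
We integrate over $I_j$ and use (3.1) and (5.4). There is $c>0$ such that, for $R$ large and $\varepsilon$ small,
$$
\int_{I_j}(\mathcal B'-\mathcal R)\,dt\ge c\,n_j-CR^2|n_{j+1}-n_j|.
$$
Fix such an $R$. Summing over $j\in J$ and using (5.3) and (5.6), we find
$$
\Big(c-\frac{CR^2}{L}\Big)\sum_{j\in J}n_j\le C\big(R\varepsilon+R^2\delta\big)K.
$$
Fix $L$ so that the first factor is at least $c/2$. Since $\sum_{j\in J}n_j\ge C_0^{-L}K$, we reach a contradiction by taking $\varepsilon$, and then $\delta$, small enough. ∎

### 5.2. Reduction to an exponential cascade

**Lemma 5.2.** *There exist a critical solution and $\theta\in(0,1)$ such that*
$$
N_j\lesssim\theta^{\,j'-j}N_{j'}\qquad\text{for all integers }j\le j'.\tag{5.7}
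$$

*Proof.* Let $u$ be any critical solution. If $(N_j)$ were bounded, Proposition 5.1 would give $\sum_{j\in\mathbb Z}N_j<\infty$. Then $N_{\pm k}\to0$, and Proposition 5.1 on $\{-k,\dots,k\}$ would give $N_0=0$. Reversing time if necessary, we may thus assume that $s_j=\sum_{i=0}^jN_i\to\infty$.

Since $s_j\le C(N_0+N_j)$, we have $s_j\le2CN_j$ for $j\ge j_0$. Hence $s_{j-1}\le\theta s_j$ with $\theta=1-\frac1{2C}$, and (5.7) holds for $j_0\le j\le j'$.

Along a sequence $j\to\infty$, the pairs in $\mathcal K$ which define $u^j$ converge to a critical pair. By Lemma 2.3 (i), for each $i\in\mathbb Z$, the $i$-th interval of the limiting solution has length $\lim N_j^2|I_{j+i}|$. By Lemma 3.2, this solution satisfies (5.7) on all of $\mathbb Z$. ∎

### 5.3. Conclusion

*Proof of Theorem 1.2.* Let $u$ be given by Lemma 5.2. Since $|I_j|\sim N_j^{-2}$, after a time translation its lifespan is $(-\infty,0)$, and $|t|\sim N_j^{-2}$ on $I_j$.

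**Step 1.** Regularity. By (5.7), $\sum_{i\le j}N_i\lesssim N_j$. Corollary 4.4 gives
$$
\|\nabla_\xi u\|_{S(I_j)}\lesssim N_j.\tag{5.8}
$$

**Step 2.** Decay. The pseudo-conformal transform $\tilde u$, defined by (2.1), is a critical solution on $(0,\infty)$. Its intervals are the images of the $I_j$ under $t\mapsto-1/t$, and have length $\sim N_j^2$. Its scales are therefore $\tilde N_j\sim N_j^{-1}$, and $\sum_{i\ge j}\tilde N_i\lesssim N_j^{-1}$ by (5.7). For $s=-1/t$ and $\zeta\in\mathbb R^d$,
$$
\|(\nabla-i\zeta)\tilde u(s)\|_{L^2}=\tfrac12\|(x+2it\nabla-2\zeta)u(t)\|_{L^2}.
$$
Apply Corollary 4.4 to $\tilde u$, and combine the result with (5.8) and $|t|N_j\sim N_j^{-1}$. We get
$$
\inf_{x_0\in\mathbb R^d}\|(x-x_0)u(t)\|_{L^2}\lesssim N_j^{-1},\qquad t\in I_j.\tag{5.9}
$$

**Step 3.** The virial identity. Let $\rho$ and $p$ be associated with $u$, and set
$$
\bar x(t)=\frac1{M_c}\int x\rho\,dx,\qquad\bar\xi=\frac1{M_c}\int p\,dx,\qquad\mathcal V(t)=\int(x-\bar x(t))\cdot p\,dx.
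$$
The infimum in (5.9) is attained at $\bar x(t)$, and $\mathcal V$ is unchanged if $p$ is replaced by $p-\xi(t)\rho$. By (5.8) and (5.9), $\mathcal V$ is bounded on the whole lifespan.

The same two bounds allow us to integrate (2.5) and (2.6) against $1$ and $x$, by truncation. We find that $\bar\xi$ is constant, that $\bar x'=2\bar\xi$, and that
$$
\mathcal V'(t)=2\|(\nabla-i\bar\xi)u\|_{L^2}^2+\frac{2d}{d+2}\,a(t)\|u\|_{L^q_x}^q\ge\frac{2d}{d+2}(\kappa_*-\kappa)\|u\|_{L^q_x}^q .
$$
Here we applied (1.2) to $e^{-i\bar\xi\cdot x}u$. By (3.1), $\mathcal V$ increases by a fixed positive amount on every $I_j$. This contradicts its boundedness.

Hence $\mathcal L(m)<\infty$ whenever $\kappa m^{2/d}<M(Q)^{2/d}$. Global existence and scattering follow from Lemma 2.2 (i). ∎

*Proof of Corollary 1.3.* For small $h$, apply Lemma 2.2 (ii) on $\mathbb R$ to $u$ and its translate $u(t,x+h)$. Letting $h\to0$, we get $\|\nabla u\|_{S(\mathbb R)}\le C\|\nabla u_0\|_{L^2}$. Thus $\nabla F(u)\in L^{q'}(\mathbb R)$, and (2.2) gives scattering in $H^1$. This proves (i). Statement (ii) is Lemma 2.3 (i) with $I=\mathbb R$. ∎
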